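\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,multicol}
\usepackage{hyperref}
\usepackage[capitalize]{cleveref}

\numberwithin{equation}{subsection}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{warning}[equation]{Warning}

\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\ind{ind}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\SO{SO}
\newcommand\bbC{\mathbb C}
\newcommand\bbR{\mathbb R}
\newcommand\fa{\mathfrak a}
\newcommand\cP{\mathcal P}
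\newcommand\el{\textnormal{ell}}
\newcommand\st{\textnormal{st}}
\newcommand\tn{\textnormal}
\newcommand\mathdef{\textsf}
\newcommand\pair[1]{\langle #1\rangle}

\title[Endoscopic enhancements and supercuspidal support]{Endoscopic enhancements and supercuspidal support\\ for all reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Aubert--Moussaoui--Solleveld conjectured that a representation of a reductive $p$-adic group is supercuspidal exactly when the enhancement of its $L$-parameter is cuspidal in Lusztig's sense.
We prove an endoscopic form of this conjecture for every reductive group over every $p$-adic field, without assuming a Langlands correspondence.
The restriction of the parameter to the Weil group is replaced by a stable character with vanishing Jacquet modules.
From such a character we construct a complex reductive group, and a stable character for each of its distinguished nilpotent orbits.
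Every discrete series occurs in one of these, and endoscopic transfer provides it with enhancements.
We show that the generalized Springer correspondence computes the Levi subgroup of its supercuspidal support from the enhancements.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Two kinds of cuspidality}
Let $F$ be a $p$-adic field and $\tau$ a supercuspidal representation of $\SO_3(F)$.
The parabolic induction of $|\cdot|^{1/2}\otimes\tau$ to the split group $\SO_5(F)$ contains a discrete series.
Its character is not stable.
To make it stable one has to add a second representation, and that representation is supercuspidal.
In a quite different setting, the regular nilpotent orbit of $\SL_2(\bbC)$ carries two equivariant local systems.
The first is obtained by induction from the torus and the second is cuspidal in the sense of Lusztig \cite{Lus84}.

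Aubert--Moussaoui--Solleveld conjectured that this resemblance is the general rule \cite[Conjectures 6.10, 7.8]{AMS}.
An enhanced $L$-parameter determines a complex reductive group, namely the centralizer of the Weil group, together with a nilpotent orbit and a local system on it.
The corresponding representation should be supercuspidal if and only if the local system is cuspidal.
More generally, the generalized Springer correspondence should compute the supercuspidal support.
Dillery--Schwein \cite{DS} developed the Galois side of this picture for rigid inner twists, so that the conjecture applies uniformly to all reductive groups.

The conjecture is known in cases where there is an explicit Langlands correspondence.
For classical groups it comes from M{\oe}glin's classification \cite{Moe,Xu,Mou}, and for unipotent representations from Lusztig's \cite{LusU}.
When $p$ is large, Mishra \cite{Mis} recently constructed a correspondence in which it is built in.
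Bertoloni Meli--Koshikawa \cite{BMK} established its counterpart on the spectral side of the categorical Langlands conjecture.
None of this work says whether cuspidal local systems govern the supercuspidal representations of an arbitrary group, such as $E_8(\mathbb Q_2)$.

\subsection{An endoscopic form of the conjecture}
Our goal is to show that they do.
The conjecture sees the Weil group only through its centralizer, and cuspidality depends only on the identity component of that centralizer.
We will recover this connected group, the nilpotent orbit, and the enhancement from harmonic analysis.

Let $G$ be a quasi-split reductive $F$-group and $M$ a Levi subgroup.
Call a virtual character \mathdef{null} if its proper Jacquet modules vanish.
Suppose a unitary supercuspidal representation $\sigma$ of $M(F)$ occurs in a stable null character.
Projecting $\sigma$ to such characters gives a \mathdef{primitive pair} $(M,\Sigma)$; see Definition~\ref{def:primitive}.
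The reader should think of $\Sigma$ as the stable character of a discrete parameter of $M$ that is trivial on $\SL_2$.
Let $T$ be the identity component of $Z(\widehat M_\tn{sc})^\Gamma$.
Each $s\in T$ defines an endoscopic group $G_s$ of $G$ that has $M$ as a Levi subgroup.

\begin{theorem}[Proposition~\ref{prop:datum}, Theorem~\ref{thm:stable}]
Let $(M,\Sigma)$ be a primitive pair.
\begin{enumerate}
\item The corank-one reducibility points of $\sigma$ in the groups $G_s$ define a connected complex reductive group $H$ with maximal torus $T$.
The group defined in the same way for $G_s$ is $H_s=Z_H(s)^\circ$.
\item The graded Hecke algebra of $\sigma$ is that of $H$, with equal parameters on each simple factor.
\item If $H$ is semisimple, each distinguished nilpotent orbit $u$ of $H$ gives a stable elliptic character $\Theta^G_{\Sigma,u}$ of $G(F)$.
Its Jacquet modules at $M$ are given by Euler characteristics of the fixed-point varieties in the Springer fiber of~$u$.
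\end{enumerate}
\end{theorem}

Now let $\pi$ be a discrete series representation of an inner form $G'$ of $G$.
We take the endoscopic character identity as the definition of its \mathdef{enhancement}: for $u$ distinguished in a semisimple $H_s$, let
\[
\rho_\pi(s,u)=\text{the coefficient of $\pi$ in the transfer of }\Theta^{G_s}_{\Sigma,u}.
\]
For fixed $u$, and extended by zero, this is a class function on $A(u)=\pi_0(Z_H(u))$.
Its irreducible constituents have cuspidal supports in Levi subgroups $K$ of $H$.
Each such $K$ determines a Levi subgroup $L_K$ of $G$, dual to the centralizer of $Z(K)^\circ$ in $\widehat G$, just as in \cite{AMS,DS}.

\begin{theorem}[Theorem~\ref{thm:main}]
Let $\pi$ be a discrete series representation of $G'(F)$.
\begin{enumerate}
\item There are a primitive pair and a distinguished $u$ with $\rho_\pi(1,u)\neq0$.
\item The representation $\pi$ is supercuspidal if and only if all constituents of all its enhancements are cuspidal.
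\item In general, the Levi subgroup of the supercuspidal support of $\pi$ corresponds to the smallest of the groups $L_K$ arising from these constituents.
\end{enumerate}
\end{theorem}

There is no hypothesis on $p$, on ramification, or on genericity.
In particular, every supercuspidal representation lies over a primitive pair and an orbit in Lusztig's short list of cuspidal orbits.
For a symplectic factor of $H$, say, the partition must be $(2,4,\dots,2n)$, which is M{\oe}glin's condition that there be no gaps.
Corollary~\ref{cor:FS} records what this implies for Fargues--Scholze parameters.

We should be clear about what remains open.
We do not identify $H$ with the centralizer of a homomorphism from the Weil group.
Nor do we show that the data in (1) are unique or that $\rho_\pi$ is the character of a representation.
So our theorem is the conjecture with its Galois ingredient replaced by $\Sigma$, and not a Langlands correspondence; see Remark~\ref{rem:expected}.

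The starting point of the proof is due to M{\oe}glin \cite{Moe}: project a discrete series to the stable characters, where it survives because of its formal degree, and study the Jacquet modules of the result.
She controls these by twisted transfer to a general linear group, which has no analogue for most groups.
We use positivity in its place.
In \Cref{sec:elliptic} we study the adjoint of the Jacquet functor on elliptic characters, whose Gram matrix is computed by Solleveld's Hecke algebras \cite{Sol}.
In \Cref{sec:endo} we stabilize this adjoint, by a recursion of the shape that Arthur used for weighted orbital integrals \cite{Art99}.
Every term of the resulting decomposition of the Gram matrix is positive semidefinite.
In \Cref{sec:stable} we show that this forces the existence of $H$ and the equality of parameters, and we solve the recursion.
For generic $\sigma$ the parameters can also be approached through Shahidi's work \cite{Sha}, which we do not use.
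Finally, \Cref{sec:support} compares Jacquet modules with Lusztig's induction.

\subsection{Notation}
The field $F$ is a finite extension of $\mathbb Q_p$ with absolute Galois group $\Gamma$.
Reductive groups are connected and representations are complex.
Parabolic induction and restriction are normalized, characters are multiplied by the square root of the Weyl discriminant, and transfer factors omit $\Delta_\tn{IV}$.
Discrete series are unitary.
The following symbols recur.

\begin{multicols}{2}
\begin{description}
\item[$A_G$, $\fa_G^*$] split center, $X^*(A_G)\otimes\bbR$
\item[$D(G)$] complex virtual characters of $G(F)$
\item[$e_P$, $e_P^\st$] elliptic induction (\S\ref{sec:ell:background}, \S\ref{sec:endo:background})
\item[$G_S$, $Z_S$] see \S\ref{sec:endo:background}
\item[$i_P$, $r_P$] parabolic induction, restriction
\item[$\cP(M)$] parabolics with Levi factor $M$
\item[$W(M)=W^G(M)$] $N_{G(F)}(M)/M(F)$
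\item[$W_H$] Weyl group of $(H,T)$
\item[$x_\lambda$] twist of $x\in D(M)$ by $\lambda\in\fa_M^*$
\item[$\chi_{\lambda,s,u}$] see \S\ref{sec:stable:springer}
\end{description}
\end{multicols}

\section{Elliptic induction}\label{sec:elliptic}
In this section $G$ is any reductive $F$-group.
We define the adjoint of the Jacquet functor on elliptic characters and establish three things about it: where its values are supported, when their formal degree vanishes, and what their Jacquet modules are.

\subsection{Background on elliptic characters}\label{sec:ell:background}
The space $D(G)$ is graded by the characters of $A_G(F)$.
We call an element \mathdef{unitary} if only unitary characters of $A_G(F)$ occur in it.
Let $D_\el(G)$ be the span of the real twists of Arthur's elliptic tempered characters.
Integration over the elliptic set defines a Hermitian form $\pair{-,-}$ on $D(G)$.
By convention, the graded pieces are orthogonal and real twists are isometries.

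\begin{fact}\label{fact:ell}
\begin{enumerate}
\item \cite{Art93} We have $D(G)=\bigoplus_L i_Q\bigl(D_\el(L)^{W(L)}\bigr)$, summed over conjugacy classes of Levi subgroups.
The terms with $L\neq G$ make up both the radical of the form and the kernel of restriction to the elliptic set.
On $D_\el(G)$ the form is positive definite, and pairing with a discrete series gives its coefficient.
\item \cite{Art93} In the span of the tempered irreducibles, the elliptic characters are the orthogonal complement of that radical for the form making the irreducibles orthonormal.
\item \cite{SS} The form $\pair{-,-}$ is the Euler--Poincar\'e pairing with fixed character of $A_G(F)$.
\item \cite{Her} If $\Theta\in D_\el(G)$ is unitary and $Q\neq G$, the real central exponents of $r_Q\Theta$ are nonzero elements of the closed cone spanned by the roots of $Q$.
\end{enumerate}
\end{fact}

\begin{definition}
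For $P\in\cP(M)$, \mathdef{elliptic induction} is the map $e_P\colon D(M)\to D_\el(G)$ defined by
\[
\pair{\Theta,e_Px}=\pair{r_P\Theta,x}\qquad\text{for all }\Theta\in D_\el(G).
\]
\end{definition}

It exists because a Bernstein block contains only a finite-dimensional space of elliptic characters with a given character of $A_G(F)$.
It has the same effect on infinitesimal characters as $i_P$.

\subsection{Null characters}
Say $\Theta\in D(G)$ is \mathdef{$M$-supported} if $r_Q\Theta=0$ unless the Levi factor of $Q$ contains a conjugate of $M$.
So null means $G$-supported.

\begin{lemma}\label{lem:langlands}
Write $\Theta=\sum_L i_Q\Theta_L$ as in Fact~\ref{fact:ell}(1).
If $\nu\in\fa_L^*$ is antidominant for $Q\in\cP(L)$, then the parts of $r_Q\Theta$ and $|W(L)|\Theta_L$ with real central exponent $\nu$ agree on the elliptic set.
\end{lemma}

\begin{proof}
By the Geometrical Lemma, modulo induced characters $r_Q\Theta$ is the sum of $|W(L)|\Theta_L$ and of Jacquet modules of elliptic characters of Levi subgroups $L'\supsetneq L$.
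By Fact~\ref{fact:ell}(4) the latter have no antidominant exponent.
\end{proof}

\begin{lemma}\label{lem:null}
A unitary null character is elliptic, and its constituents have unitary supercuspidal support.
In particular, any discrete series that occurs in it is supercuspidal.
\end{lemma}

\begin{proof}
It is elliptic by Lemma~\ref{lem:langlands}, so its constituents are tempered.
The Aubert involution \cite{Aub} is an alternating sum of the operators $i_Qr_Q$, so it fixes a null character up to sign.
Hence each constituent $\pi$ also has tempered Aubert dual.
At the Levi subgroup of the supercuspidal support, the Jacquet module of the dual along $P$ has the same class as that of $\pi$ along the opposite of $P$.
The exponents therefore lie in two opposite cones, and vanish.
\end{proof}

\subsection{Formal degrees}
For unitary $\Theta\in D_\el(G)$ put $\deg\Theta=\sum_\delta d(\delta)\pair{\Theta,\delta}$, where $\delta$ runs over the discrete series and $d(\delta)$ is the formal degree.

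\begin{lemma}\label{lem:degree}
If $x\in D(M)$ is orthogonal to all twists of discrete series and $e_Px$ is unitary, then $\deg e_Px=0$.
\end{lemma}

\begin{proof}
Let $f\in C_c^\infty(M(F))$ have trace zero on properly induced representations and on twists of discrete series.
We claim that
\begin{equation}\label{eq:degree}
\sum\nolimits_\delta d(\delta)\tr r_P\delta(f)=0,
\end{equation}
where $\delta$ runs over the discrete series of $G(F)$ with a given infinitesimal character.
By the trace Paley--Wiener theorem, this says that the elliptic part of $\sum d(\delta)r_P\delta$ is a combination of twists of discrete series, which proves the lemma.

We induct on $G$, the case $G=M$ being the hypothesis on $f$.
Let $f_n$ be the translate of $f$ by $a^n$, where $a\in A_M(F)$ strictly contracts the unipotent radical of $P$.
For $n$ large, Casselman \cite{Cas} gives a function $f_n^G$ supported in $J\cdot\operatorname{supp}(f_n)\cdot J$, with $J$ a fixed compact open subgroup, such that $\tr\pi(f_n^G)=\tr r_P\pi(f_n)$ for all $\pi$.
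For $n$ large it vanishes on $A_G(F)$.

Apply the Plancherel formula \cite{Wal} to $f_n^G$, with a fixed character of $A_G(F)$.
A proper Levi subgroup $L$ contributes an integral of $d(\delta)\mu(\delta)\tr r_Pi_Q\delta(f_n)$ over its discrete series $\delta$.
The function $\mu(\delta)$ depends only on the infinitesimal character of $\delta$.
By the Geometrical Lemma, the trace is the sum of the traces of $f_n$ on the Jacquet modules of those conjugates of $(L,\delta)$ that contain $M$.
So the contribution of $L$ vanishes by induction.
Hence $\sum_\delta d(\delta)\tr r_P\delta(f_n)=0$ for $n$ large, where $\delta$ now runs over the discrete series of $G(F)$ with the fixed character of $A_G(F)$.
This is a finite sum of exponentials in $n$, so it vanishes for $n=0$.
Letting the Bernstein center of $G$ act on $f$ isolates one infinitesimal character.
\end{proof}

\subsection{Hecke algebras}
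Let $\sigma$ be a unitary supercuspidal representation of $M(F)$.
We first recall the case of a Levi subgroup $L$ in which $M$ is maximal \cite{Sil}.
Let $\lambda\in\fa_M^*$ be orthogonal to $\fa_L^*$ and positive for $P$.
Then $i_P^L\sigma_\lambda$ is reducible for at most one such $\lambda$.
If there is one, we call $L$ \mathdef{singular}.
In that case $W^L(M)$ has order two and fixes $\sigma$, and $e^L_P\sigma_\lambda$ is a discrete series with Jacquet module $\sigma_\lambda$.
For every other such $\lambda$ we have $e_P^L\sigma_\lambda=0$.
If $L$ is not singular then the two Jacquet modules of any subquotient of $i_P^L\sigma_\lambda$ have the same class, for all real $\lambda$.

Let $W_\sigma$ be the group generated by the reflections of the singular $L$.
After fixing a chamber, the stabilizer of $\sigma$ in $W(M)$ is $W_\sigma\rtimes R$.

\begin{fact}[{\cite[Theorems B, C]{Sol}}]\label{fact:hecke}
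The finite-length representations of $G(F)$ whose supercuspidal supports are real twists of $\sigma$ form a category equivalent to that of finite-dimensional modules with real weights over $\mathbb H\rtimes\bbC[R,\natural]$.
Here $\mathbb H$ is the graded Hecke algebra of $W_\sigma$ whose parameters are the reducibility points above, and $\natural$ is a $2$-cocycle.
The equivalence preserves temperedness and commutes with parabolic restriction.
\end{fact}

The multiplicity of $\sigma_\lambda$ in $r_P\pi$ depends on $P$ only through its $W_\sigma$-chamber, and is invariant under $W_\sigma$ acting on the pair $(\lambda,P)$.
It is therefore a weight multiplicity of the corresponding $\mathbb H$-module, and we call $(\lambda,P)$ a \mathdef{weight}.

Fix the action of $\fa_G$ and define elliptic virtual $\mathbb H$-modules by the recipe of Fact~\ref{fact:ell}(2,3).
For a weight $x$, let $\theta_x$ be the elliptic virtual module that represents the multiplicity of $x$ on elliptic virtual modules, for the Euler--Poincar\'e pairing.
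Let $\beta(x,x')$ be the multiplicity of $x'$ in $\theta_x$.

\begin{proposition}\label{prop:hecke}
\begin{enumerate}
\item For $P,P'\in\cP(M)$,
\[
r_{P'}e_P\sigma_\lambda=\frac1{|W_\sigma|}\sum_{w\in W(M)}\sum_{\lambda'}\beta\bigl((\lambda,P),(\lambda',w^{-1}P')\bigr)\,w(\sigma_{\lambda'}).
\]
\item Let $x\in D(M)$ be unitary and null.
Then $e_Px_\lambda$ is $M$-supported.
Moreover, $r_{P'}e_Px_\lambda$ is a sum of real twists of unitary null characters whose infinitesimal characters are $W(M)$-conjugate to ones occurring in $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Induction and restriction between $\mathbb H$ and $\mathbb H\rtimes\bbC[R,\natural]$ are exact, adjoint on both sides, and preserve tempered modules and semisimple modules.
So they are adjoint for both forms in Fact~\ref{fact:ell}(2,3), and they preserve elliptic classes.
It follows that $e_P\sigma_\lambda$ is the induction of $\theta_{(\lambda,P)}$.
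Its restriction to $\mathbb H$ is the sum of the $R$-conjugates of $\theta_{(\lambda,P)}$.
This gives the coefficients of the $\sigma_{\lambda'}$ in the first part, and the others follow by conjugation.

For the second part, let $x$ and $y$ be unitary null characters of Levi subgroups $M$ and $M'$, each with a single infinitesimal character.
Suppose that $\pair{e_Px_\lambda,e_{P'}y_{\lambda'}}\neq0$.
We claim that $M$ and $M'$ are conjugate by an element matching these infinitesimal characters.

By Lemma~\ref{lem:null} we may conjugate so that $x$ and $y$ have the same unitary supercuspidal support $(M_0,\sigma)$.
Choose $P_0\subseteq P$ and $P_0'\subseteq P'$ in $\cP(M_0)$.
Conjugating by $W_\sigma$, we may assume that they lie in the same chamber.
Only nonsingular walls then separate $P_0$ from $P_0'$.
So the intertwining operator between the two progenerators is invertible on real twists of $\sigma$, and identifies the two resulting algebras together with their $R$-gradings.

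Tensoring with representations of $R$ gives an action of the class functions on $R$ on the Grothendieck group.
The adjoint of $f$ is $\bar f$ for both of our forms, so the action preserves elliptic classes.
It commutes with $r_P$ and $r_{P'}$, hence with $e_P$ and $e_{P'}$.
Since $x$ is elliptic with unitary supercuspidal support, $M$ contains no singular Levi subgroup, and $x$ is a projective character of $R\cap W^M(M_0)$ supported on the elements with fixed space $\fa_M$ \cite{Art93}.
The same holds for $y$.
Let $f$ be the indicator function of the elements of $R$ whose fixed space is $R$-conjugate to $\fa_M$.
Then $fx=x$, so $fy\neq0$.
Hence $\fa_{M'}$ is $R$-conjugate to $\fa_M$, as claimed.

To finish, let $M'$ be minimal among the Levi subgroups at which $e_Px_\lambda$ has a nonzero Jacquet module.
That Jacquet module is null.
Each of its isotypic components $y$, for the infinitesimal character, satisfies $\pair{e_Px_\lambda,e_{P'}y}=\pair{y,y}$, and the claim applies.
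\end{proof}

\section{Stabilizing elliptic induction}\label{sec:endo}
From now on $G$ is quasi-split and $G'$ is an inner form of $G$.
In this section we write the elliptic induction of a stable character as a sum of endoscopic transfers.
We then define primitive pairs and show that there are enough of them.

\subsection{Background on endoscopy}\label{sec:endo:background}
Transfer of functions exists by work of Waldspurger and Ng\^o, so the following results of Arthur are unconditional.

\begin{fact}[{\cite[Proposition 3.5, Theorems 6.1, 6.2]{Art96}, \cite[Chapter XI]{MW}}]\label{fact:arthur}
Let $E$ be an elliptic endoscopic group of $G'$ with transfer factor $\Delta$.
\begin{enumerate}
\item An element of $D_\el(G)$ that is stable on the elliptic set is stable.
\item If $\Psi\in D_\el(E)$ is stable, then $\Tr\Psi(\delta)=\sum_\gamma\Delta(\gamma,\delta)\Psi(\gamma)$ is the character of an element of $D_\el(G')$.
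\item For $\Theta\in D_\el(G')$ there is a unique stable $\Theta_E\in D_\el(E)$ whose value at an elliptic $\gamma$ is the average of $\Delta(\gamma,\delta)^{-1}\Theta(\delta)$ over the conjugacy classes $\delta$ related to $\gamma$.
\end{enumerate}
\end{fact}

For $E=G$ we write $\Theta^\st$ for $\Theta_E$.
When $G'=G$ this is the orthogonal projection to the stable characters, and we put $e_P^\st x=(e_Px)^\st$.
Up to a nonzero factor that is the same for all elliptic tori, $\deg\Theta$ is the term of the trivial orbit in the germ expansion of $\Theta$ at the identity.
So, as in \cite{Moe},
\begin{equation}\label{eq:stabledegree}
\deg\Theta^\st=0\iff\deg\Theta=0.
\end{equation}
By Casselman's theorem \cite{Cas}, Jacquet modules of stable characters are stable.
With Lemma~\ref{lem:langlands}, this shows that the components $\Theta_L$ of a stable character are stable.

Fix a Levi subgroup $M$.
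For a Levi subgroup $L\supseteq M$, let $T_L$ be the identity component of $Z(\widehat L_\tn{sc})^\Gamma$, where $\widehat L_\tn{sc}$ is the preimage of $\widehat L$ in $\widehat G_\tn{sc}$.
Put $T=T_M$.
We identify $\fa=X_*(T)\otimes\bbR$ with the complement of $\fa_G^*$ in $\fa_M^*$.

For a subgroup $S\subseteq T$, the group $Z_{\widehat G}(S)^\circ\cdot{}^LM$ defines a quasi-split group $G_S$ with Levi subgroup $M$.
For instance $G_{T_L}=L$.
Let $Z_S$ be the group of elements of $T$ that are central in $\widehat G_S$, and put $Z=Z_1$.
The group $W^{G_S}(M)\subseteq W(M)$ fixes $S$ pointwise.
A parabolic subgroup of $G$ containing $M$ determines one of $G_S$, which we denote by the same letter.

For $s\in T$ the group $G_s$ is endoscopic for $G$, and it is elliptic when $Z_s$ is finite.
Likewise $G_{\langle S,s\rangle}$ is endoscopic for $G_S$.
Normalize the transfer factor for $G$ by $\Delta_s(m,m)=1$ for $m\in M(F)$, and that for $G'$ by
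\[
\Delta_s(\gamma,\delta')=\Delta_s(\gamma,\delta)\pair{\operatorname{inv}(\delta,\delta'),s}.
\]
Here $\delta\in G(F)$ is stably conjugate to $\delta'$, and the invariant is taken in the cohomology of the adjoint torus.
Translating $s$ by $z\in Z$ multiplies $\Delta_s$ by $\zeta(z)$, where $\zeta$ is the Kottwitz character of $G'$.
Write $\Tr_s$ and $\Theta_s$ for the maps of Fact~\ref{fact:arthur}, and take them to be zero if $G_s$ is not elliptic.
An elliptic stable class contains $[Z_s:Z]$ times as many conjugacy classes in $G'$ as in $G_s$, so
\begin{equation}\label{eq:adjoint}
\pair{\Theta,\Tr_s\Psi}=[Z_s:Z]\pair{\Theta_s,\Psi}.
\end{equation}

\begin{remark}
We follow the usual practice of suppressing $z$-extensions, which are not needed if $G$ is split.
In general a character of $G_S$ means a character of a $z$-extension with prescribed behavior on the kernel.
A bounded $L$-embedding, restricted to ${}^LM$, gives a unitary character of the preimage of $M(F)$.
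We twist by it to identify characters of this preimage with characters of $M(F)$.
On pairs $(m,m)$ the transfer factor is a constant multiple of this same character, which is why the normalization above is possible.
It also follows that the identification is $W^{G_S}(M)$-equivariant.
Other auxiliary data differ by a character of the whole $z$-extension and give the same objects.
So every statement about $G$ applies to $G_S$, with $T/Z$ replaced by $T/Z_S$.
\end{remark}

\subsection{Jacquet modules}
The next two lemmas are forms of Hiraga's compatibility between transfer and Jacquet modules \cite{Hir}; see also \cite[Appendix~C]{Xu}.
We prove them in order to fix the constants.
Both use Casselman's formula $r_Q\Theta(la)=\Theta(la)$, valid for $l\in L(F)$ and sufficiently contracting $a\in A_L(F)$.
These values determine $r_Q\Theta$.

\begin{lemma}\label{lem:components}
Let $\Theta\in D_\el(G')$, let $L\supseteq M$ and $Q\in\cP(L)$, and let $t\in T$ be such that $L_t=G_{\langle T_L,t\rangle}$ is elliptic in $L$.
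If $Q$ transfers to a parabolic subgroup $Q'$ of $G'$ then, on the elliptic set of $L_t$,
\[
\sum_{s\in tT_L}r_Q\Theta_s=|T_L\cap Z|\,(r_{Q'}\Theta)_t.
\]
Otherwise the left side is zero.
\end{lemma}

\begin{proof}
If $Q$ does not transfer then $\zeta$ is nontrivial on $T_L\cap Z$ \cite[\S2]{Art99}, and the sum vanishes.
Suppose that it transfers.
Fourier inversion on elliptic stable classes shows that $\Theta=\sum_E|\operatorname{Out}(E)|^{-1}\Tr\Theta_E$ on the elliptic set.
Both sides are elliptic characters, so this holds everywhere.

Let $\delta$ be strongly regular with centralizer $I$.
The pairs $(E,\gamma)$ related to $\delta$ are classified by $\widehat I^\Gamma/Z(\widehat G)^\Gamma$.
So
\[
\Theta(\delta)=\sum\nolimits_\kappa\Delta_\kappa(\gamma_\kappa,\delta)\,\Theta_\kappa(\gamma_\kappa),
\]
summed over those $\kappa\in\widehat I^\Gamma/Z(\widehat G)^\Gamma$ that give elliptic data.
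Now let $\delta$ be related to an elliptic $\gamma\in L_t(F)$.
The conjugacy classes in the stable class of $\delta$ form a torsor under the dual of $\widehat I^\Gamma/Z(\widehat L)^\Gamma$.
Averaging over them against $\Delta_t(\gamma,\delta)^{-1}$ retains the $\kappa$ in $tZ(\widehat L)^\Gamma/Z(\widehat G)^\Gamma=tT_L/(T_L\cap Z)$.
For these, $\gamma_\kappa=\gamma$.
Also $\Delta_s(\gamma,\delta)=\Delta_t(\gamma,\delta)$ for $s\in tT_L$, since both are transfer factors for $L_t$ with the same normalization.
Replace $\gamma$ by $\gamma a$ and apply Casselman's formula.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $G'=G$, let $G_s$ be elliptic, and let $\Psi\in D_\el(G_s)$ be stable and $M$-supported.
Then $\Tr_s\Psi$ is $M$-supported, and for $P\in\cP(M)$,
\[
r_P\Tr_s\Psi=\sum_{w\in W(M)/W^{G_s}(M)}w\bigl(r_{w^{-1}P}\Psi\bigr).
\]
\end{lemma}

\begin{proof}
Let $L$ be any Levi subgroup.
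The stable classes related to $la$ have the form $j(l)j(a)$ for admissible isomorphisms $j$ of maximal tori.
At such a class, $\Psi$ agrees with its Jacquet module at the centralizer of $j(A_L)$.
So the class contributes only if $j(A_L)$ is conjugate into $A_M$, and then $L$ contains a conjugate of $M$.
For $L=M$, the contributing $j$ may be taken to preserve $A_M$.
The contributing classes are then the $w^{-1}(la)$, with $w$ as in the statement.
Each has transfer factor $1$, because $\Delta_s$ is invariant under $G(F)$-conjugation of its second argument.
\end{proof}

\begin{corollary}\label{cor:recursion}
If $x\in D(M)$ is stable then
\[
e_Px=\sum_{s\in T}\frac1{|Z_s|}\Tr_s\bigl(e_P^{G_s,\st}x\bigr).
\]
The terms with $s\in Z$ add up to $e_P^\st x$.
\end{corollary}

\begin{proof}
Lemma~\ref{lem:components} with $L=M$ and $t=1$ gives $\pair{r_P\Theta,x}=|Z|^{-1}\sum_s\pair{\Theta_s,e_P^{G_s,\st}x}$.
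Now use \eqref{eq:adjoint}.
\end{proof}

\subsection{Primitive pairs}
Choose a finite $W(M)$-stable set of infinitesimal characters of $M$, and let $U$ be the finite-dimensional space of unitary null characters supported on it.
Let $U^\st$ be the subspace of stable characters and $\mathsf p\colon U\to U^\st$ the orthogonal projection.
It commutes with $W(M)$.

\begin{definition}\label{def:primitive}
A \mathdef{primitive pair} is a pair $(M,\Sigma)$ with $\Sigma=\mathsf p\sigma\neq0$, for some such $U$ and some supercuspidal representation $\sigma\in U$.
We allow $M=G$, and we regard $\sigma$ as part of the data.
\end{definition}

\begin{warning}
One expects every stable null character to be a combination of supercuspidal representations.
We do not know this in general, because the elliptic characters attached to $R$-groups of supercuspidal representations are also null.
The next proposition is our substitute.
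It says that $\Sigma$ behaves under elliptic induction exactly as $\sigma$ does.
\end{warning}

For each group $G_S$, define operators $C=C^S(\lambda,P;\lambda',P')$ on $U$ by $r_{P'}e_P^{G_S}x_\lambda=\sum_{\lambda'}(Cx)_{\lambda'}$.
This is possible by Proposition~\ref{prop:hecke}(2).
Since $\pair{Cx,y}=\pair{e_Px_\lambda,e_{P'}y_{\lambda'}}$, the adjoint of each of these operators is another one.
Let $U^\circ\subseteq U^\st$ be the span of the $\mathsf p\sigma$.

\begin{proposition}\label{prop:commute}
The operators $C$ commute with $\mathsf p$.
If $x$ lies in $U^\st$, respectively $U^\circ$, then $e_P^\st x_\lambda$ is $M$-supported and its Jacquet modules at $M$ are sums of real twists of elements of $U^\st$, respectively $U^\circ$.
\end{proposition}

\begin{proof}
We induct on $\dim G_\tn{der}$.
Let $x\in U^\st$.
By Corollary~\ref{cor:recursion}, Lemma~\ref{lem:transfer}, and induction, $e_Px_\lambda-e_P^\st x_\lambda$ is $M$-supported and its Jacquet modules at $M$ come from $U^\st$.
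By Proposition~\ref{prop:hecke}(2), $e_P^\st x_\lambda$ is then $M$-supported with Jacquet modules coming from $U$.
These are stable, so they come from $U^\st$.
Hence the operators $C$ preserve $U^\st$.
As their adjoints do too, they commute with $\mathsf p$.
By Proposition~\ref{prop:hecke}(1) they therefore preserve $U^\circ$, and the same subtraction proves the statement for $U^\circ$.
\end{proof}

\begin{theorem}\label{thm:exhaust}
Let $\Theta\in D_\el(G)$ be stable and unitary with $\deg\Theta\neq0$.
Then $\pair{r_P\Theta,\Sigma_\lambda}\neq0$ for some primitive pair $(M,\Sigma)$, some $P\in\cP(M)$, and some $\lambda\in\fa$.
\end{theorem}

In the proof, each space $U$ may be replaced by any larger one.
So if $G$ is a Levi subgroup of a larger group, the pair can be taken to be primitive for that group.

\begin{proof}
Let $M$ be minimal among the Levi subgroups at which $\Theta$ has a nonzero Jacquet module.
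These Jacquet modules are stable and null, so they come from some $U^\st$.
The $e_P^\st x_\lambda$ with $x\in U^\st$ and $\lambda\in\fa$ span a finite-dimensional space.
Subtract from $\Theta$ its orthogonal projection to this space.
By Proposition~\ref{prop:commute}, the Jacquet modules of the difference at $M$ come from $U^\st$.
They are also orthogonal to the twists of $U^\st$, so they vanish.
The subtraction has no effect at Levi subgroups that contain no conjugate of $M$.
Repeating it, we write $\Theta$ as a sum of terms $e_P^\st x_\lambda$ with $x\in U_j^\st$, for pairwise nonconjugate Levi subgroups $M_j$.

Split each $x$ into its components in $U_j^\circ$ and in the orthogonal complement of $U_j^\circ$ in $U_j^\st$.
This gives $\Theta=\Theta'+\Theta''$, and $\pair{\Theta',\Theta''}=0$ by Proposition~\ref{prop:commute}.
The second components are orthogonal to all supercuspidal representations, hence to all discrete series by Lemma~\ref{lem:null}.
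So $\deg\Theta''=0$ by Lemma~\ref{lem:degree} and \eqref{eq:stabledegree}.
It follows that $\Theta'\neq0$ and $\pair{\Theta,\Theta'}\neq0$.
\end{proof}

\section{Constructing stable characters}\label{sec:stable}
Fix a primitive pair $(M,\Sigma)$ with $\Sigma=\mathsf p\sigma$.
In this section we solve the recursion of Corollary~\ref{cor:recursion} for the twists of $\Sigma$.
Corank one produces the group $H$, corank two determines the Hecke algebra, and Springer theory handles the general case.

\subsection{The root datum}
Let $L$ be a Levi subgroup in which $M$ is maximal, so that $T/T_L\simeq\bbC^\times$.
In the next lemma $S$ ranges over the subgroups of $T$ that contain $T_L$ with finite index.

\begin{lemma}\label{lem:rankone}
If $L$ is not singular for $\sigma$ then no $G_S$ is.
If $L$ is singular, there is a subgroup $S_L$ such that $G_S$ is singular exactly when $S\subseteq S_L$, and all these groups have the same reducibility point.
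\end{lemma}

\begin{proof}
Write $|S|$ for $[S:T_L]$.
Fix $P$ and a positive $\lambda$ orthogonal to $\fa_L^*$, and put
\[
a_S=\frac{\|e_P^{G_S}\Sigma_\lambda\|^2}{\|\Sigma\|^2},\qquad
b_S=\frac{\|e_P^{G_S,\st}\Sigma_\lambda\|^2}{|Z_S|\,\|\Sigma\|^2}.
\]
Take both to be zero for any subgroup $S$ with $G_S=M$.
By Proposition~\ref{prop:commute}, $a_S$ is $1$ if $\lambda$ is a reducibility point of $\sigma$ in $G_S$, and is $0$ otherwise.
Also $b_S\geq0$.
If $b_S\neq0$ then $a_S=1$, so $W^{G_S}(M)$ has order two and the sum in Lemma~\ref{lem:transfer} has one term.
Pairing Corollary~\ref{cor:recursion} for $G_S$ with $e_P^{G_S}\Sigma_\lambda$ therefore gives
\begin{equation}\label{eq:rankone}
a_S=\sum_{s\in T/T_L}b_{\langle S,s\rangle}.
\end{equation}

Let $S_1,\dots,S_n$ be the maximal subgroups with $a_S=1$.
Then $b_{S_i}=1/|S_i|$.
As $S_i/T_L$ is cyclic, \eqref{eq:rankone} shows that $a_S=1$ for all $S\subseteq S_i$.
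In particular, if $n\geq1$ then $\lambda$ is the reducibility point in $L$.

It remains to see that $n\leq1$.
By descending induction in \eqref{eq:rankone}, $b_S=1/|S_i|$ whenever $S$ lies in $S_i$ and in no other $S_j$.
Suppose $n\geq2$, and let $S$ be maximal among the subgroups lying in two of the $S_i$, say $S_1$ and $S_2$.
The indices $[S_1:S]$ and $[S_2:S]$ are distinct and greater than one.
The terms of \eqref{eq:rankone} with $s$ in $S_1\smallsetminus S$ or $S_2\smallsetminus S$ give
\[
1\geq\Bigl(1-\frac1{[S_1:S]}\Bigr)+\Bigl(1-\frac1{[S_2:S]}\Bigr)\geq\frac12+\frac23,
\]
which is absurd.
\end{proof}

For each singular $L$, let $\pm\alpha$ be the two characters of $T$ with kernel $S_L$.
Let $k_\alpha>0$ be the absolute value of $\alpha$ at the reducibility point, and let $\Phi\subset X^*(T)$ be the set of these characters.

\begin{proposition}\label{prop:datum}
The set $\Phi$ is the root system of a complex reductive group $H$ with maximal torus $T$ and Weyl group $W_H=W_\sigma$.
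For any $S\subseteq T$, the roots attached to $G_S$ are those of $H_S=Z_H(S)^\circ$, with the same $k_\alpha$.
If $w\in W(M)$ and $\pair{w\Sigma,\Sigma}\neq0$ then $w\Phi=\Phi$.
\end{proposition}

\begin{proof}
The reflection $s_\alpha\in W^L(M)$ lies in $W^{G_{S_L}}(M)$, so it fixes $\ker\alpha$ pointwise.
Hence $\xi-s_\alpha\xi\in\mathbb Z\alpha$ for every $\xi\in X^*(T)$, which defines a coroot $\alpha^\vee\in X_*(T)$.
The reflections fix $\sigma$, so they preserve $\Phi$, and we have a reduced root datum.
The statement about $G_S$ is Lemma~\ref{lem:rankone}.
Finally, the numbers $a_S$ determine $\Phi$, and they are the eigenvalues of self-adjoint operators $C$ on $\Sigma$.
So if $w\Phi\neq\Phi$ then $w\Sigma$ and $\Sigma$ lie in different eigenspaces of one of these operators.
\end{proof}

Note that $W_H$ fixes $\Sigma$ and that $Z_S$ is central in $H_S$.
Each $P\in\cP(M)$ determines a Borel subgroup of $H$ containing $T$, and we use this to write weights as pairs $(\lambda,B)$.

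\begin{example}\label{ex:torus}
Let $G$ be split and let $M$ be a torus.
Then every unitary character $\sigma$ gives a primitive pair with $\Sigma=\sigma$.
The group $H$ is the connected centralizer in $\widehat G_\tn{sc}$ of the parameter of $\sigma$, and $k_\alpha=1$.
In the example of $\SO_5$ from the introduction, $T=\bbC^\times$ and $G_{-1}=\SO_3\times\SO_3$ is singular.
So $S_L=\{\pm1\}$ and $H=\SL_2$.
\end{example}

\subsection{Background on Springer fibers}\label{sec:stable:springer}
In this subsection we assume that $k$ is constant on each irreducible component of $\Phi$.
Rescaling $\fa$ on each component reduces everything here to the case $k=1$.

For $\lambda\in\fa$ let $H^\lambda=Z_H(\lambda)$, and let $V_\lambda\subseteq\Lie H$ be the sum of the root spaces with $\alpha(\lambda)=k_\alpha$.
A \mathdef{triple} $(\lambda,s,u)$ consists of such a $\lambda$, an element $u\in V_\lambda$, and a semisimple $s\in H^\lambda$ fixing $u$.
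It defines a $W_H$-invariant function $\chi_{\lambda,s,u}$ on weights, supported over $W_H\lambda$, by
\[
\chi_{\lambda,s,u}(\lambda,B)=\text{the Euler characteristic of }\{B'\in H^\lambda\cdot B: s\in B',\ u\in\Lie B'\}.
\]
We omit $s$ when it is $1$.
For $s\in T$, sorting the $s$-fixed Borel subgroups into $H_s$-orbits gives
\begin{equation}\label{eq:localize}
\chi_{\lambda,s,u}=\sum_{w\in W_H/W_{H_s}}w\chi^{H_s}_{\lambda,u}.
\end{equation}

Call a triple \mathdef{elliptic} if $Z_H(\lambda,s,u)$ is finite.
Equivalently, $H_s$ is semisimple, $u$ is distinguished in it, and $\lambda=\lambda_u:=kh/2$, where $h$ is the neutral element of an $\mathfrak{sl}_2$-triple through $u$.
For the group $H_S$ attached to $G_S$, elliptic means that the centralizer is finite modulo $Z_S$.

Let $u$ be nilpotent and $\lambda=\lambda_u$, so that $A(u)=\pi_0(Z_H(\lambda,u))$.
If $Z_H(\lambda,u)^\circ$ is a torus, with Lie algebra $\mathfrak z$, put $\varepsilon_u(a)=\det(1-a\mid\mathfrak z)$.
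Otherwise put $\varepsilon_u=0$.
The conjugacy classes of elliptic triples $(\lambda,s,u)$ correspond to the classes $a$ of $A(u)$ with $\varepsilon_u(a)\neq0$, and
\begin{equation}\label{eq:centralizer}
|Z_H(\lambda,s,u)|=|Z_{A(u)}(a)|\,\varepsilon_u(a).
\end{equation}
By a \mathdef{series} we mean the span of the irreducible characters of $A(u)$ with a given cuspidal support \cite{Lus84}.
The principal series is the one supported on $T$.

Let $Q_H$ be a parabolic subgroup of $H$ with Levi factor $K\supseteq T$.
Let $\varphi(s,v)$ be the trace function of a virtual $K^\lambda$-equivariant constructible sheaf on $V_\lambda\cap\Lie K$.
Its \mathdef{induction} $\ind\varphi(s,u)$ is the integral of $\varphi$, with respect to Euler characteristic, over the $H^\lambda$-conjugates of $Q_H$ that contain $s$ and $u$.

\begin{fact}\label{fact:springer}
Let $\lambda=\lambda_u$.
\begin{enumerate}
\item Multiplication by $\varepsilon_u$ preserves each series.
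\item The irreducible tempered $\mathbb H$-modules with real weights are indexed by the pairs $(u,\rho)$ with $\rho$ in the principal series.
For a weight $x$, the character $a\mapsto\chi_{\lambda,a,u}(x)$ lies in the principal series and contains $\rho$ as often as the module $(u,\rho)$ contains $x$.
The Euler--Poincar\'e pairing is $|A(u)|^{-1}\sum_a\varepsilon_u(a)\rho(a)\overline{\rho'(a)}$ for equal $u$, and zero for nonconjugate $u$.
\item Each constituent of $\ind\varphi(-,u)$ has cuspidal support in a Levi subgroup of $K$.
The series of a cuspidal datum is spanned by the functions $\ind\varphi(-,u)$ in which $(K,\varphi)$ is a conjugate of that datum.
Such $\varphi$ are supported on elliptic triples of $K$.
\end{enumerate}
\end{fact}

For (1), let $j$ be the inclusion of the orbit of $u$.
Then $\operatorname{Ext}^*_H(j_!\rho,j_*\rho')=\Hom_{A(u)}(\rho,\rho'\otimes\operatorname{Sym}\mathfrak z^*)$, and this vanishes for different series by the orthogonal decomposition of the equivariant derived category \cite{RR}.
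Part (2) is \cite{KL,LusII,LusIII} together with \cite{Ree,OS}.
The first claim of (3) follows from transitivity of induction \cite{LusGr}.
For the second, the multiplicities of $\rho$ in these inductions are the weight multiplicities of the irreducible tempered module $(u,\rho)$ over Lusztig's Hecke algebra of the datum \cite{LusII,LusIII}.
They form a matrix of full rank because formal characters of irreducible modules are linearly independent \cite[Theorem 5.5]{EM}, \cite[Theorem 4.4.2]{BC}.

\begin{lemma}\label{lem:gram}
We have
\[
\beta(x,x')=\sum_{[\lambda,s,u]}\frac{\chi_{\lambda,s,u}(x)\chi_{\lambda,s,u}(x')}{|Z_H(\lambda,s,u)|}
=\sum_{s\in T}\ \sum_{[\lambda,u]}\frac{\chi^{H_s}_{\lambda,u}(x)\,\chi_{\lambda,s,u}(x')}{|Z_{H_s}(\lambda,u)|}.
\]
The first sum is over $H$-classes of elliptic triples and the last over $H_s$-classes of pairs with finite centralizer.
\end{lemma}

\begin{proof}
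By Fact~\ref{fact:springer}(1,2), the elliptic virtual modules at $u$ are the functions in the principal series that are supported where $\varepsilon_u\neq0$.
The component of $\theta_x$ at $u$ is thus $a\mapsto\chi_{\lambda,a,u}(x)/\varepsilon_u(a)$ on that set.
With \eqref{eq:centralizer} this gives the first equality.

The $H$-classes of triples are the $W_H$-orbits of the indices $(s,[\lambda,u])$ in the last sum.
Let $W'$ be the stabilizer of one index.
By \eqref{eq:localize}, the sum of $\chi^{H_s}_{\lambda,u}(x)$ over its orbit is $\chi_{\lambda,s,u}(x)/[W':W_{H_s}]$.
Since $|Z_H(\lambda,s,u)|=[W':W_{H_s}]\,|Z_{H_s}(\lambda,u)|$, the second equality follows.
\end{proof}

\begin{lemma}\label{lem:independent}
For fixed $\lambda$, the functions $\chi_{\lambda,u}$ with $u\in V_\lambda/H^\lambda$ are linearly independent.
\end{lemma}

\begin{proof}
Conjugate $u$ so that $h\in\fa$, and put $\nu=\lambda-\lambda_u$.
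Choose $B$ by ordering the roots first by $-\nu$ and then by $h$.
Then $V_\lambda\cap\Lie B$ is the part of $V_\lambda$ where $\nu\leq0$.
By $\mathfrak{sl}_2$-theory, the parabolic subgroup $\nu\leq0$ of $H^\lambda$ has a dense orbit on this space through $u$.
So $\chi_{\lambda,u'}(\lambda,B)=0$ unless $u'$ lies in the closure of the orbit of $u$.
For $u'=u$ it is positive, since the variety is nonempty and has no odd cohomology \cite{DLP}.
The lemma follows by triangularity.
\end{proof}

\subsection{The stable characters}
Let $f$ be a finitely supported $W_H$-invariant function on weights.
Say $\Theta\in D(G)$ has \mathdef{symbol} $f$ if it is $M$-supported and, for all $P\in\cP(M)$,
\[
r_P\Theta=\frac1{|W_H|}\sum_{w\in W(M)}\sum_\lambda f(\lambda,w^{-1}P)\,w(\Sigma_\lambda).
\]
By Propositions~\ref{prop:hecke} and~\ref{prop:commute}, $e_P\Sigma_\lambda$ has symbol $\beta((\lambda,P),-)$.
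By Lemma~\ref{lem:transfer}, if a stable elliptic character of an elliptic $G_s$ has symbol $f$, then its transfer to $G$ has symbol $\sum_{w\in W_H/W_{H_s}}wf$.

\begin{theorem}\label{thm:stable}
\begin{enumerate}
\item The function $k$ is constant on each irreducible component of $\Phi$.
\item There are unique stable characters $\Theta^G_{\Sigma,u}\in D_\el(G)$, indexed by the classes of elliptic pairs $(\lambda_u,u)$, such that for all $\lambda\in\fa$ and $P\in\cP(M)$,
\[
e_P^\st\Sigma_\lambda=\sum_u\frac{\chi_{\lambda_u,u}(\lambda,P)}{[A(u):Z]}\,\Theta^G_{\Sigma,u}.
\]
\item The character $\Theta^G_{\Sigma,u}$ has symbol $\chi_{\lambda_u,u}$.
\end{enumerate}
\end{theorem}

The index $[A(u):Z]$ is unchanged if $T$ is replaced by a finite cover, so there is no ambiguity in applying the theorem to $G_s$.

\begin{proof}
We induct on $\dim G_\tn{der}$.

The function $k$ is $W_H$-invariant.
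So for (1), passing to a Levi subgroup, we may assume that $T$ has rank two and $\Phi$ has type $B_2$ or $G_2$.
Let $k_l$ and $k_s$ be the long and short parameters, and suppose that they differ.
Choose $s$ such that the roots of $H_s$ are the long roots.
Then $G_s$ is a proper elliptic endoscopic group, so we have its character $\Psi=\Theta^{G_s}_{\Sigma,u}$ for $u$ regular.
Put $\lambda=\lambda_u$ and let $P$ make $\lambda$ dominant for $H_s$.
Every automorphism of $\Phi$ lies in $W_H$, so $\pair{w\Sigma,\Sigma}=0$ for $w\notin W_H$ by Proposition~\ref{prop:datum}.
The symbol of $\Tr_s\Psi$ then shows that $\pair{r_P\Tr_s\Psi,\Sigma_\lambda}>0$.
Hence $e_P\Sigma_\lambda\neq0$, so $\theta_{(\lambda,P)}\neq0$, and $\lambda$ is the central character of a tempered $\mathbb H$-module.

By \cite{Opd}, a nonzero real central character of this kind either equals $k_\alpha\alpha^\vee/2$ for some root $\alpha$, or satisfies
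\[
\#\{\alpha:\alpha(\lambda)=k_\alpha\}=\#\{\alpha:\alpha(\lambda)=0\}+2.
\]
At our $\lambda$ the short roots take the values $0$ and $\pm k_l$, and both sets above have two elements.
So the equation fails.
The root whose coroot is a positive multiple of $\lambda$ is short with value $k_l$ in type $B_2$, and long with value $2k_l$ in type $G_2$.
So the first alternative fails too.
This contradiction proves (1).

Now let $x=(\lambda,P)$ and consider Corollary~\ref{cor:recursion} for $\Sigma_\lambda$.
The left side has symbol $\beta(x,-)$.
By induction and \eqref{eq:localize}, the term of $s\notin Z$ has as its symbol the term of $s$ in the last sum of Lemma~\ref{lem:gram}.
(If $G_s$ is not elliptic then $H_s$ is not semisimple, and both terms are zero.)
Subtracting, we find that $e_P^\st\Sigma_\lambda$ has symbol
\begin{equation}\label{eq:symbol}
\sum_u\frac{\chi_{\lambda_u,u}(x)}{[A(u):Z]}\,\chi_{\lambda_u,u}.
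\end{equation}
If a combination of the $e_P^\st\Sigma_\lambda$ has symbol zero, then it is orthogonal to all of them, and so it is zero.
The functions $\chi_{\lambda_u,u}$ are nonzero and have disjoint supports.
So for each $u$ exactly one such combination has symbol $\chi_{\lambda_u,u}$.
Call it $\Theta^G_{\Sigma,u}$.
Then (3) holds, and (2) follows from \eqref{eq:symbol}.
\end{proof}

\section{Cuspidal support}\label{sec:support}
In this section we attach enhancements to the discrete series of $G'(F)$.
We show that the Jacquet functor is adjoint to Lusztig's induction on them, and deduce the main theorem.

\subsection{Enhancements}
Keep the primitive pair $(M,\Sigma)$.
Jacquet modules of elliptic characters need not be elliptic, so we first give coordinates to all stable characters.

\begin{lemma}\label{lem:coordinates}
Let $\Psi\in D(G)$ be stable and let $\lambda\in\fa$.
There are unique numbers $m_\Psi(\lambda,u)$ such that, for all $P\in\cP(M)$,
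\[
\pair{r_P\Psi,\Sigma_\lambda}=\sum_{u\in V_\lambda/H^\lambda}m_\Psi(\lambda,u)\,\chi_{\lambda,u}(\lambda,P).
\]
If $\Psi$ is elliptic then $m_\Psi$ is supported on elliptic pairs, where it equals $\pair{\Psi,\Theta^G_{\Sigma,u}}/[A(u):Z]$.
If $\Psi$ vanishes on the elliptic set then $m_\Psi$ vanishes on elliptic pairs.
\end{lemma}

\begin{proof}
Uniqueness is Lemma~\ref{lem:independent}, and the elliptic case is Theorem~\ref{thm:stable}.
It remains to treat the induction $\Psi$ of a stable elliptic character of a proper Levi subgroup.
Apply the Geometrical Lemma, and then Theorem~\ref{thm:stable} to the conjugates $L\supseteq M$ of that Levi subgroup.
This writes the left side, as a function of $P$, as a combination of functions $\chi^K_{\lambda,u}$ with $K=H_{T_L}$.
The left side is invariant under $W_{H^\lambda}$, so we may average over that group.
By passing to $T_L$-fixed points, the average of $\chi^K_{\lambda,u}$ is seen to be a multiple of $\chi_{\lambda,u}$.
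The pair $(\lambda,u)$ is not elliptic in $H$, because $T_L$ fixes it.
\end{proof}

\begin{definition}
Let $\pi$ be a discrete series of $G'(F)$.
For an elliptic triple $(\lambda,s,u)$ with $s\in T$, put
\[
\rho_\pi(s,u)=\pair{\pi,\Tr_s\Theta^{G_s}_{\Sigma,u}}=\frac{|Z_{H_s}(\lambda,u)|}{|Z|}\,m_{\pi_s}(\lambda,u).
\]
\end{definition}

The second equality is \eqref{eq:adjoint}.
Conjugation by $W_H$ fixes $\Sigma$ and respects the normalization of the transfer factors, so $\rho_\pi$ depends only on the $H$-class of the triple.
Extending by zero, we obtain for each nilpotent $u$ a class function $\rho_\pi(-,u)$ on $A(u)$.
As $(M,\Sigma)$ and $u$ vary, these are the \mathdef{enhancements} of $\pi$.
They transform under $Z$ by $\zeta^{-1}$.

\subsection{Comparison of restrictions}
Suppose $H$ is semisimple, and let $Q_H$ be a parabolic subgroup with Levi factor $K\supseteq T$.
Then $L=L_K=G_{Z(K)^\circ}$ is a Levi subgroup of $G$ with $T_L=Z(K)^\circ$.
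Choose $Q\in\cP(L)$ inducing $Q_H$.
For $t\in T$ consider the stable character $y_t=\sum_{s\in tT_L}r_Q\pi_s$ of $L_t$.
Fix $\lambda$, and for a class function $\psi$ put
\[
(\rho_\pi,\psi)=\sum_{[s,u]}\frac{\rho_\pi(s,u)\,\overline{\psi(s,u)}}{|Z_H(\lambda,s,u)|},
\]
summed over the $H^\lambda$-classes of elliptic triples with this $\lambda$.

\begin{proposition}\label{prop:compare}
There are constants $c_t>0$ such that, for every $\varphi$ supported on elliptic triples of $K$,
\[
(\rho_\pi,\ind\varphi)=\sum_{t\in T/T_L}c_t\sum_v m_{y_t}(\lambda,v)\,\overline{\varphi(t,v)}.
\]
Here $v$ runs over the $K_t^\lambda$-orbits in $V_\lambda\cap\Lie K_t$.
\end{proposition}

\begin{proof}
In this proof only, write $W$, $W_s$, $W'$, $W'_s$ for the Weyl groups of $H^\lambda$, $H_s^\lambda$, $K^\lambda$, $K_s^\lambda$.
For each $s\in T$, only the open orbit $u_s$ of $V_\lambda\cap\Lie H_s$ can give an elliptic triple.
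Put $m(s)=m_{\pi_s}(\lambda,u_s)$, a $W$-invariant function of finite support.
The $W$-orbit of $s$ has $|W|/(|W_s|\,|\pi_0Z_{H^\lambda}(s)|)$ elements, and $|Z_H(\lambda,s,u_s)|=|\pi_0Z_{H^\lambda}(s)|\,|Z_{H_s}(\lambda,u_s)|$.
So
\[
(\rho_\pi,\ind\varphi)=\frac1{|Z|\,|W|}\sum_{s\in T}|W_s|\,m(s)\,\overline{\ind\varphi(s,u_s)}.
\]
Let $I(s)$ be the value at $u_s$ of the induction of the function $\varphi(s,-)$ from $K_s$ to $H_s$.
The $s$-fixed conjugates of $Q_H$ fall into $H_s^\lambda$-orbits indexed by $W'\backslash W/W_s$.
Hence
\[
\ind\varphi(s,u_s)=\sum_{w\in W}\frac{|W'_{ws}|}{|W_s|\,|W'|}\,I(ws),
\qquad\text{and so}\qquad
(\rho_\pi,\ind\varphi)=\sum_{s\in T}\frac{|W'_s|}{|Z|\,|W'|}\,m(s)\,\overline{I(s)}.
\]

For $B\subseteq Q_H$, fibering Borel subgroups over parabolic subgroups gives
\[
\chi^{H_s}_{\lambda,u_s}(\lambda,B)=\sum\nolimits_v\ind_{K_s}^{H_s}(1_v)(u_s)\,\chi^{K_s}_{\lambda,v}(\lambda,B),
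\]
where $1_v$ is the indicator function of the orbit of $v$.
By transitivity of Jacquet functors and the uniqueness in Lemma~\ref{lem:coordinates}, it follows that $m_{r_Q\pi_s}(\lambda,v)=m(s)\ind(1_v)(u_s)$.
So $m(s)\overline{I(s)}=\sum_vm_{r_Q\pi_s}(\lambda,v)\overline{\varphi(s,v)}$.
Both $W_s'$ and $\varphi(s,-)$ depend only on $sT_L$, and summing over each coset finishes the proof.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $\pi$ be a discrete series of $G'(F)$, and let $L_\pi$ be the Levi subgroup of $G$ corresponding to the Levi subgroup of its supercuspidal support.
\begin{enumerate}
\item There are a primitive pair and a distinguished $u$ with $\rho_\pi(1,u)\neq0$.
\item If a constituent of an enhancement of $\pi$ has cuspidal support on $K$, then $L_K$ contains a conjugate of $L_\pi$.
\item For some constituent of some enhancement, $L_K$ is conjugate to $L_\pi$.
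\end{enumerate}
In particular, $\pi$ is supercuspidal if and only if all constituents of its enhancements are cuspidal.
\end{theorem}

\begin{proof}
Part (1) follows from Theorems~\ref{thm:exhaust} and~\ref{thm:stable}, since $\deg\pi^\st\neq0$ by \eqref{eq:stabledegree}.

For (2), take $\lambda=\lambda_u$.
By \eqref{eq:centralizer}, $(\rho_\pi,\psi)$ is the usual inner product on $A(u)$ of $\rho_\pi/\varepsilon_u$ with $\psi$.
By Fact~\ref{fact:springer}(1), the functions $\rho_\pi$ and $\rho_\pi/\varepsilon_u$ have nonzero components in the same series.
So by Fact~\ref{fact:springer}(3), after conjugating $K$, we have $(\rho_\pi,\ind\varphi)\neq0$ for some $Q_H$ and some $\varphi$ supported on elliptic triples.
By Proposition~\ref{prop:compare}, some $m_{y_t}$ is nonzero at an elliptic pair.
Then $L_t$ is elliptic in $L_K$, and by Lemma~\ref{lem:coordinates} the character $y_t$ does not vanish on the elliptic set.
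Lemma~\ref{lem:components} now shows that $Q$ transfers to $G'$ and that $r_{Q'}\pi\neq0$.

For (3), let $L=L_\pi$ and $Q\in\cP(L)$.
Then $r_{Q'}\pi$ is a nonzero sum of supercuspidal representations.
Take its part with one character of $A_L(F)$ and twist that part to be unitary.
Its stable average has nonzero degree by \eqref{eq:stabledegree}.
Apply Theorem~\ref{thm:exhaust} to $L$, choosing the pair $(M,\Sigma)$ to be primitive for $G$.
By Lemmas~\ref{lem:components} and~\ref{lem:coordinates}, we get $m_{y_1}(\lambda,v)\neq0$ for an elliptic pair $(\lambda,v)$ of $K=H_{T_L}$.
In particular $Z(K)^\circ=T_L$.
Some $m_{\pi_s}$ is then nonzero, so $H$ is semisimple.
Let $\varphi$ be the indicator function of the conjugates of $T_L\times\{v\}$.
Proposition~\ref{prop:compare} gives $(\rho_\pi,\ind\varphi)\neq0$.
By Fact~\ref{fact:springer}(3), some constituent of an enhancement has cuspidal support in a Levi subgroup of $K$.
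By (2) that Levi subgroup is $K$ itself.
\end{proof}

\subsection{The local Langlands conjectures}
To finish, we relate our results to $L$-parameters.
Write $\phi_\pi$ for the semisimple parameter that Fargues--Scholze \cite{FS} attach to $\pi$, after fixing an isomorphism $\bbC\simeq\overline{\mathbb Q}_\ell$.

\begin{corollary}\label{cor:FS}
Let $\pi$ be a unitary supercuspidal representation of $G(F)$.
There are a primitive pair $(M,\mathsf p\sigma)$ and a nilpotent orbit $u$ of its group $H$, carrying a cuspidal local system on which $Z$ acts trivially, such that $\phi_\pi$ is conjugate to $\phi_\sigma\otimes|\cdot|^{\lambda_u}$.
\end{corollary}

\begin{proof}
Take the data of Theorem~\ref{thm:main}(1).
Any constituent of $\rho_\pi(-,u)$ is a local system of the required kind.
Hansen \cite[Theorem 1.1]{Han} showed that excursion operators preserve the functions with vanishing stable orbital integrals.
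Hence the part of a stable character with a given parameter is stable, and so $\mathsf p$ and $\Theta\mapsto\Theta^\st$ preserve parameters.
Since parameters are compatible with parabolic induction \cite{FS}, every constituent of $\Theta^G_{\Sigma,u}$ has parameter $\phi_\sigma\otimes|\cdot|^{\lambda_u}$.
\end{proof}

\begin{remark}\label{rem:expected}
In the setting of Example~\ref{ex:torus}, the pair $(\Sigma,u)$ is literally an $L$-parameter, and $H$ is the group used in \cite{AMS,DS}, up to isogeny and components.
In general one expects the following: $\phi_\sigma$ is discrete for $M$, the character $\Sigma$ is a multiple of the stable character of its packet, $H$ is its connected centralizer in $\widehat G_\tn{sc}$, and $k=1$.
The function $\rho_\pi(-,u)$, for $u$ distinguished, should then be a multiple of the character of the restricted enhancement.
We have proved none of these identifications.
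What Theorem~\ref{thm:main} shows is that the appearance of cuspidal local systems in the supercuspidal spectrum does not depend on them.
\end{remark}

\end{document}
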